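\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\overline{\mathcal A}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
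\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Non-uniruledness for Shimura Varieties\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the reduction, at an odd prime $p$ of hyperspecial level, of a Shimura variety of Hodge type with $\QQ$-simple adjoint group and sufficiently small level. We prove that only finitely many members of its prime-to-$p$ tower are covered by rational or elliptic curves; in particular only finitely many are uniruled. Inseparable unirulings are allowed, the subgroups defining the tower are arbitrary, and the ordinary locus may be empty. The proof combines an Arakelov inequality which holds up to isogeny with a count of modular forms vanishing along part of the boundary. The same finiteness holds for the non-supersingular central leaves of the Siegel moduli space.
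\end{abstract}

\maketitle

\tableofcontents

\section*{Overview}

The first section is about a single abelian variety over the function field of a curve in characteristic $p$. Its height cannot be bounded in terms of the genus of the curve and the number of points of bad reduction, since a Frobenius twist multiplies the height by $p$. We show that such a bound does hold for a member of smallest height of the isogeny class (Theorem \ref{thm:arakelov}).

In the second section we study the congruence covers of the base of a family of abelian varieties. We look for modular forms which vanish to high order along the boundary components where the cover has small ramification. If these components are few such forms exist, and they force a moving curve to have large height compared with its number of bad points. The difficulty is that this lower bound is needed for the isogenous family given by the first section, and the isogeny depends on the curve. We arrange for the isogeny to be defined over the Igusa tower, and we make the count uniform over all subvarieties of one Siegel space. The result is a group-theoretic necessary condition for a cover to be swept out by rational or elliptic curves (Theorem \ref{thm:criterion}).

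The last section contains the main result, Theorem \ref{thm:main}: in the prime-to-$p$ tower over a Shimura variety of Hodge type with $\QQ$-simple adjoint group, only finitely many members are covered by rational or elliptic curves in characteristic $p$. For deep principal level we obtain more, namely that no such curve meets the $\mu$-ordinary locus. We end with central leaves and with examples showing the role of the hypotheses.

The motivation is the theorem of Tai and Mumford that complex locally symmetric varieties of deep level are of general type, and so are not uniruled. In characteristic $p$ this implication fails, and whether the reductions are uniruled is a separate question. To our knowledge it had not been answered for non-compact Shimura varieties of Hodge type in general.

\section{Heights in an isogeny class}

\subsection{History}
Over the complex numbers, a locally symmetric variety of sufficiently deep level is of general type \cite[Ch.~IV]{AMRT}, \cite{Mu}. Nadel \cite{Na} went further and excluded all curves of small genus. In the Siegel case his result is the following.
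\begin{thm}[Nadel]
If $N$ is large in terms of $g$, the complex moduli space of principally polarized abelian varieties of dimension $g$ with full level $N$ structure contains no curve of geometric genus at most one.
\end{thm}
This is closely related to the Arakelov inequality of Faltings \cite{Fa} and Deligne \cite{De}.
\begin{thm}[Faltings, Deligne]
The Hodge bundle of a non-isotrivial semistable family of $g$-dimensional abelian varieties over a complex curve of genus $b$, with $s$ singular fibers, has degree at most $\frac g2(2b-2+s)$.
\end{thm}
Both statements are false in characteristic $p$: Moret-Bailly \cite{MB81} constructed non-constant abelian schemes over $\mathbb P^1$, and these have level structures of every level prime to $p$. Moreover a variety of general type can be unirational \cite{Sh}. Sawin \cite{Sa} obstructed uniruledness of certain moduli spaces of pointed genus one curves by means of Frobenius eigenvalues, which requires information on the slopes of modular forms. For towers over a one-dimensional base the growth of the genus was studied by Cadoret and Tamagawa \cite{CT}.

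The arguments of this section have two sources. Descending a family along Frobenius until its Kodaira-Spencer class is nonzero goes back to Szpiro \cite{Sz}. Dividing an abelian variety by an infinitesimal subgroup read off from the Harder-Narasimhan filtration of its Lie algebra is a method of R\"ossler \cite{Ro} and Yuan \cite{Yu}; Yuan used it to make the Hodge bundle nef by an isogeny. Here we combine the two operations, in order to descend along Frobenius only a part of the Hodge bundle.

\subsection{Hodge bundles and boundary divisors}
\begin{ass}
We fix a prime $p$, an algebraic closure $\FF$ of $\FF_p$, and an integer $n\geq3$ prime to $p$. The letter $k$ denotes an algebraically closed extension of $\FF$, and no constant will depend on it. A \emph{curve} $B$ is smooth, projective and connected over $k$; its genus is $b$, its function field is $K$, and its absolute Frobenius is $\Phi$. Every abelian variety $A$ over $K$ is assumed to have constant $n$-torsion. A \emph{$p$-isogeny} is an isogeny whose degree is a power of $p$.
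\end{ass}

Let $A$ have dimension $g$. By Raynaud's criterion it extends to a semi-abelian scheme $\cG$ over $B$. We write $E_A=(\Lie\cG)^\vee$ for the Hodge bundle and $h(A)=\deg E_A$ for the height. We write $\Sigma$ for the set of points of bad reduction and $s(A)$ for their number. We will use the following known facts.

\begin{enumerate}
\item[(F1)] One has $h(A)\geq0$ and $h(A^\vee)=h(A)$ \cite{MB85}. The variety $(A\times A^\vee)^4$ has a principal polarization (Zarhin's trick).

\item[(F2)] Let $\cA_g$ be the moduli scheme over $\FF$ of principally polarized abelian varieties with level $n$ structure. We fix a smooth projective toroidal compactification $\bA_g$ whose boundary $D$ has simple normal crossings \cite{FC}. A principally polarized $A$ gives a map $f\colon B\to\bA_g$, and $h(A)=\deg f^*\lambda$, where $\lambda$ is the Hodge line bundle. The bundle $\lambda$ comes from an ample line bundle on the minimal compactification. Hence $h(A)=0$ only if $A$ is defined over $k$. Also, for every line bundle $H$ there is $a>0$ such that $a\lambda-H$ is generated over $\cA_g$ by its global sections.

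\item[(F3)] The first de Rham cohomology of the universal family extends to a vector bundle on $\bA_g$, which is an extension of the dual of the Hodge bundle by the Hodge bundle. The Gauss-Manin connection $\nabla$ has logarithmic poles along $D$ (\cite[Ch.~VI]{FC}, \cite{La}).

\item[(F4)] Let $T=\prod_{\ell\neq p}T_\ell A$. The inertia group at $v\in\Sigma$ acts on $T$ through its tame quotient. A generator acts by an element $u$ with $(u-1)^2=0$, which is nontrivial on every $T_\ell A$. We put
\[
\delta(u)=\#\bigl(T/(u-1)T\bigr)_{\mathrm{tors}}.
\]
This is the prime-to-$p$ part of the discriminant of the monodromy pairing \cite[Exp.~IX]{SGA7}. If $A[N]$ is constant, with $N$ prime to $p$, then $N$ divides $\delta(u)$.

\item[(F5)] If $A$ is principally polarized, the monodromy pairing at $v$ is $\sum m_iq_i$. Here the $m_i$ are the multiplicities at $v$ of the pullbacks of the components of $D$, and the $q_i$ are the generators of a cone of the fan \cite[Ch.~IV]{FC}. There are finitely many cones up to equivalence. So for every $M$ there is a number $\Delta_g(M)$ such that $\ord_vf^*D\leq M$ implies $\delta(u)\leq\Delta_g(M)$.
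\end{enumerate}

We also recall the behavior of slopes under Frobenius \cite{SB}. Put $\beta=(g-1)\max(0,2b-2)$.

\begin{lem}\label{lem:slopes}
If $E$ is a vector bundle of rank at most $g$ on $B$, then
\[
\mu_{\max}(\Phi^*E)\leq p\,\mu_{\max}(E)+\beta,\qquad \mu_{\min}(\Phi^*E)\geq p\,\mu_{\min}(E)-\beta .
\]
\end{lem}
\begin{proof}
We may assume that $E$ is semistable. By Cartier descent no proper step of the Harder-Narasimhan filtration of $\Phi^*E$ is stable under the canonical connection. Each step has therefore a nonzero second fundamental form, so consecutive slopes differ by at most $2b-2$.
\end{proof}

\subsection{Two ways of lowering the height}
Let $V\colon E_A\to\Phi^*E_A$ be the dual of the $p$-th power map of $\Lie\cG$. A subbundle $W\subset E_A$ is called \emph{$V$-stable} if $V(W)\subset\Phi^*W$. The next lemma is known (see \cite{RS}, \cite{Yu}).

\begin{lem}\label{lem:quotient}
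Let $W\subset E_A$ be a $V$-stable subbundle of corank $r$. There are an isogeny $\phi\colon A\to A_1$ of degree $p^r$ and an exact sequence
\[
0\to\Phi^*(E_A/W)\to E_{A_1}\xrightarrow{\phi^*}W\to0 .
\]
In particular $h(A_1)=h(A)+(p-1)\deg(E_A/W)$.
\end{lem}
\begin{proof}
The subbundle $\mathfrak j=(E_A/W)^\vee$ of $\Lie\cG$ is a restricted subalgebra. It is therefore the Lie algebra of a finite flat subgroup $J$, of order $p^r$, of the Frobenius kernel of $\cG$. The quotient $\cG_1=\cG/J$ is semi-abelian, and the relative Frobenius factors as $\cG\xrightarrow{\phi}\cG_1\xrightarrow{\psi}\cG^{(p)}$. The kernel of $\psi$ has height one and Lie algebra $\Lie\cG/\mathfrak j$, so the image of $d\phi$ is the subbundle $\ker d\psi$. Since $\phi^{(p)}\psi$ is the relative Frobenius of $\cG_1$, the same argument shows that the image of $d\psi$ is $\ker d\phi^{(p)}=\Phi^*\mathfrak j$. We obtain an exact sequence
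\[
0\to\Lie\cG/\mathfrak j\to\Lie\cG_1\to\Phi^*\mathfrak j\to0,
\]
whose dual is the one required.
\end{proof}

\begin{lem}\label{lem:descent}
Assume moreover that $W_K\subset H^1_{dR}(A/K)$ is stable under $\nabla$. Then $A$ is $p$-isogenous over $K$ to an abelian variety $A_2$ with
\[
h(A_2)=h(A)-\Bigl(1-\frac1p\Bigr)\deg W .
\]
\end{lem}
\begin{proof}
Let $\phi\colon A\to A_1$ be as in Lemma \ref{lem:quotient}. Over $\overline K$, the cokernel of $\phi^*$ on Dieudonn\'e modules has length $r$. Hence the kernel of $\phi^*\colon H^1_{dR}(A_1/K)\to H^1_{dR}(A/K)$ has dimension at most $r$. Its intersection with $E_{A_1,K}$ already has dimension $r$, so it is contained in $E_{A_1,K}$. It follows that $E_{A_1,K}=(\phi^*)^{-1}(W_K)$, and this subspace is stable under $\nabla$. This means that the Kodaira-Spencer class of $A_1$ is zero.

Choose a polarization and a level $n$ structure on $A_1$, and consider the resulting map from $\Spec K$ to the fine moduli scheme. Polarizations and level structures lift in at most one way to a first order deformation, so the differential of this map is zero. The map therefore factors through $\Spec K^p$, that is, $A_1\cong A_2^{(p)}$ for an abelian variety $A_2$ over $K$. The relative Frobenius $A_2\to A_1$ is a $p$-isogeny, and
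\[
p\,h(A_2)=h(A_1)=p\,h(A)-(p-1)\deg W.\qedhere
\]
\end{proof}

\subsection{The Arakelov inequality up to isogeny}

\begin{thm}\label{thm:arakelov}
Every abelian variety $A$ of dimension $g$ over $K$ is $p$-isogenous over $K$ to an abelian variety $A'$ with
\[
h(A')\leq g^2p^g\max\bigl(0,\,2b-2+s(A)\bigr).
\]
\end{thm}
\begin{proof}
Heights are non-negative integers, and $s$ is invariant under isogeny. So we may assume that $A$ has the smallest height in its $p$-isogeny class, and prove the inequality for $A$. By (F1) the variety $A^\vee$ has the same minimality property. Put $\kappa=\max(0,2b-2+s(A))$, and note that $\beta+\kappa\leq g\kappa$.

We first claim that
\begin{equation}\label{eq:lie}
\mu_{\max}(E_A^\vee)\leq\beta,\qquad\mu_{\max}(E_{A^\vee}^\vee)\leq\beta .
\end{equation}
Let $\mathfrak j\subset E_A^\vee$ be the first step of the Harder-Narasimhan filtration, and suppose that its slope $m$ exceeds $\beta$. By Lemma \ref{lem:slopes} we have $\mu_{\min}(\Phi^*\mathfrak j)\geq pm-\beta>m$. So the $p$-th power map vanishes on $\mathfrak j$, and the annihilator of $\mathfrak j$ is $V$-stable. Lemma \ref{lem:quotient} then gives a variety of height $h(A)-(p-1)\deg\mathfrak j<h(A)$, a contradiction. The same argument applies to $A^\vee$.

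Apply (F3) to $Z=(A\times A^\vee)^4$, and let $\cH$ be the saturation of $H^1_{dR}(A/K)$ in the extended de Rham bundle of $Z$. It has a connection with logarithmic poles on $\Sigma$, and it contains $E_A$ as a subbundle. The quotient $\cH/E_A$ embeds in $E_Z^\vee$, so $\mu_{\max}(\cH/E_A)\leq\beta$ by \eqref{eq:lie}.

Let $W_1\subset\dots\subset W_t=E_A$ be the Harder-Narasimhan filtration, with slopes $\mu_1>\dots>\mu_t$. Put $\mu_i^+=\max(0,\mu_i)$ and $\mu_{t+1}^+=0$. Suppose that $\mu_i>p\,\mu_{i+1}^++g\kappa$ for some $i$. We have
\[
\mu_{\max}\bigl(\Phi^*(E_A/W_i)\bigr)\leq p\,\mu_{i+1}^++\beta,\qquad
\mu_{\max}\bigl((\cH/W_i)\otimes\Omega_B(\Sigma)\bigr)\leq\mu_{i+1}^++\beta+\kappa .
\]
Both numbers are smaller than $\mu_i=\mu_{\min}(W_i)$, so $W_i$ has no nonzero map to either bundle. Hence $W_i$ is stable under $V$ and under $\nabla$. Since $\deg W_i>0$, Lemma \ref{lem:descent} contradicts the minimality of $h(A)$.

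Therefore $\mu_i^+\leq p\,\mu^+_{i+1}+g\kappa$ for all $i$. This gives $\mu_1\leq g\kappa(1+p+\dots+p^{g-1})$, and $h(A)\leq g\mu_1\leq g^2p^g\kappa$.
\end{proof}

\section{Curves in towers of congruence covers}

\subsection{Constant $p$-divisible groups}

\begin{defn}
An abelian variety over a field containing $\FF$ is \emph{$p$-constant} if its $p$-divisible group becomes isomorphic, over an algebraic closure, to the base change of a $p$-divisible group over $\FF$.
\end{defn}

We use two facts on $p$-divisible groups. The group of homomorphisms between two of them does not change under an extension of algebraically closed fields; this follows from the Dieudonn\'e-Manin classification. In a family over a variety, the set of points where the geometric fiber has a given isomorphism class is locally closed \cite[Thm 3.3]{Oo}.

The variety $A'$ of Theorem \ref{thm:arakelov} need not be $p$-constant even if $A$ is. This can be repaired at the cost of a bounded factor in the height.

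\begin{lem}\label{lem:constant-model}
There is a constant $c=c(g,n,p)$ with the following property. For every curve $B$ and every $A$ of dimension $g$ over $K$, there are a finite cover $B_1\to B$ and a principally polarized, $p$-constant abelian variety $Z$ over the function field of $B_1$, such that $Z$ is $p$-isogenous to $(A\times A^\vee)^{32}$ and $h(Z)\leq c\,h(A)$. Here $h(Z)$ is computed on $B_1$.
\end{lem}
\begin{proof}
Let $U\subset\cA_{8g}$ be an integral locally closed subscheme. By the Dieudonn\'e-Manin classification, over a finite extension of $\FF(U)$ the universal abelian variety is $p$-isogenous to a $p$-constant one. After shrinking $U$, this extends to a $p$-isogeny from the universal family to an abelian scheme $A_1$ over an integral finite flat cover $U_1\to U$. After shrinking again, all the fibers of $A_1$ are $p$-constant, and $(A_1\times A_1^\vee)^4$ defines a morphism $U_1\to\cA_{64g}$.

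Choose a projective compactification of $U_1$ which maps to $\bA_{8g}$ and to $\bA_{64g}$, and let $\lambda'$ and $\lambda''$ be the pullbacks of the two Hodge line bundles. Since $\lambda'$ is big, $c_U\lambda'-\lambda''$ has a nonzero section for some $c_U>0$. We shrink $U$ so that this section has no zero on $U_1$. By noetherian induction, $\cA_{8g}$ is a finite union of subschemes $U$ equipped with such data.

The variety $(A\times A^\vee)^4$ gives a $K$-point of one of these $U$. It lifts to $U_1$ over an extension of $K$ of degree at most $\deg(U_1/U)$. We let $Z$ be the pullback of $(A_1\times A_1^\vee)^4$. The section above does not vanish identically on the corresponding curve $B_1$, so $h(Z)\leq 8c_U\deg(U_1/U)\,h(A)$.
\end{proof}

\begin{lem}\label{lem:igusa}
\begin{enumerate}
\item Let $k\subset\Omega$ be algebraically closed, let $Z$ be an abelian variety over $k$, and let $Z_\Omega\to P$ be a $p$-isogeny with $P$ $p$-constant. Then $P$ is defined over $k$.
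\item Let $P$ be a $p$-constant abelian variety over a field $F\supset\FF$. There is a Galois extension $F_\infty$ of the perfect closure of $F$, whose group is a compact $p$-adic Lie group, with the following property. If $\Omega\supset\overline F$ is algebraically closed and $P_\Omega\to Z$ is a $p$-isogeny with $Z$ $p$-constant, then its kernel is defined over $F_\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $P[p^\infty]\cong\mathbb Y_\Omega$ with $\mathbb Y$ over $k$. The homomorphism $Z[p^\infty]_\Omega\to\mathbb Y_\Omega$ is defined over $k$. So is its kernel, and so is the quotient $P$.

(2) Fix an isomorphism $\iota\colon\mathbb X_{\overline F}\to P[p^\infty]_{\overline F}$ with $\mathbb X$ over $\FF$. Since $\Aut(\mathbb X_{\overline F})=\Aut(\mathbb X)$, the formula $\sigma\mapsto\iota^{-1}\sigma(\iota)$ defines a continuous homomorphism from $\Gal(\overline F/F^{\mathrm{perf}})$ to the $p$-adic Lie group $\Aut(\mathbb X)$. Let $F_\infty$ be the fixed field of its kernel; then $\iota$ is defined over $F_\infty$. Write $Z[p^\infty]\cong\mathbb Y_\Omega$ with $\mathbb Y$ over $\FF$. The composite $\mathbb X_\Omega\to\mathbb Y_\Omega$ is defined over $\FF$. Hence the kernel of the isogeny is the image under $\iota$ of a finite subgroup scheme of $\mathbb X$.
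\end{proof}

\subsection{Modular forms vanishing on part of the boundary}
Comparing the number of modular forms with the number of conditions imposed at the boundary is the method of Tai and Mumford. We need a version whose constant does not depend on the variety on which we count.

Let $\widetilde\cA$ be obtained from some $\bA_{g'}$ by successively blowing up boundary strata, and let $D_1,\dots,D_r$ be its boundary components. Fix an ample line bundle $H$ such that $H$, $H-\lambda$ and all the $H\pm D_i$ are globally generated. As in (F2), there is $a>0$ such that $a\lambda-H$ is generated over $\cA_{g'}$ by its global sections. We use the same letters for the pullbacks of $H$ and $\lambda$.

\begin{prop}\label{prop:sections}
For every integer $R\geq1$ there is $\eta>0$ with the following property. Let $\pi\colon Y\to\widetilde\cA$ be a finite morphism from an integral scheme of dimension $d\geq1$ whose image meets $\cA_{g'}$. For each $i$ let $E_i$ be a union of connected components of the Cartier divisor $\pi^*D_i$, and assume that
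\[
H^{d-1}\cdot E_i\leq\eta\,H^{d-1}\cdot\pi^*D_i .
\]
Then for some $t>0$ there is a nonzero section of $t\lambda$ on $Y$ which vanishes on each of the divisors $RtE_i$.
\end{prop}
\begin{proof}
Let $e>0$ be the degree $H^d$ of $Y$, and let $t$ be a large multiple of $a$. Since $a\lambda-H$ has a nonzero section on $Y$,
\[
h^0(Y,t\lambda)\geq h^0\bigl(Y,\tfrac taH\bigr)=\frac{e\,t^d}{a^d\,d!}+O(t^{d-1}).
\]
Vanishing on $RtE_i$ imposes at most $\sum_{0\leq j<Rt}h^0(E_i,t\lambda-jE_i)$ conditions. As $E_i$ is open and closed in $\pi^*D_i$, the line bundles of these two divisors have the same restriction to $E_i$. The line bundle
\[
(R+1)tH-(t\lambda-jD_i)=t(H-\lambda)+j(H+D_i)+(Rt-j)H
\]
is globally generated, so it has a section which vanishes at no associated point of $E_i$. Each term of the sum is therefore at most $h^0(E_i,(R+1)tH)$. Moreover $H^{d-1}\cdot E_i\leq\eta e$, because $H-D_i$ is nef. The total number of conditions is thus at most
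\[
r\,(R+1)^d\,\frac{\eta\,e\,t^d}{(d-1)!}+O(t^{d-1}).
\]
It suffices to choose $\eta$ with $\eta\,r\,d\,a^d(R+1)^d<1$ for all $d\leq\dim\cA_{g'}$.
\end{proof}

\subsection{A criterion in terms of monodromy}
\begin{ass}
In this subsection $S$ is a smooth connected variety over $\FF$ with function field $F$, and $A\to S$ is a polarized abelian scheme of relative dimension $g$ with a level $n$ structure. We assume that its moduli map is generically finite onto its image, and that its generic fiber is $p$-constant.
\end{ass}

Let $\Gamma\subset\GL(T)$ be the image of $\pi_1(S)$ acting on the prime-to-$p$ Tate module. An open subgroup $\Gamma'\subset\Gamma$ defines a connected finite \'etale cover $S_{\Gamma'}\to S$. Put $P=(A\times A^\vee)^{32}$, and let $F_\infty$ be the field attached to $P_F$ by Lemma \ref{lem:igusa}. Let $\Gamma_\infty\subset\Gamma$ be the image of $\Gal(\overline F/F_\infty)$. It is a closed normal subgroup, and $\Gamma/\Gamma_\infty$ is a $p$-adic Lie group. All Haar measures will have total mass one.

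\begin{defn}
A \emph{boundary element} of $\Gamma$ is a topological generator of the image of an inertia group at a point of bad reduction, for the pullback of $A$ along a rational map from a curve to $S_k$. The set of boundary elements is stable under conjugation.

A variety $S'$ over $\FF$ is \emph{covered by rational or elliptic curves} if for some $k$ there are a curve $B$ of genus at most one and a non-constant rational map $B\dashrightarrow S'_k$ which sends the generic point of $B$ to a point above the generic point of $S'$.
\end{defn}
No separability is required. In particular every uniruled variety is covered by rational curves in this sense.

\begin{thm}\label{thm:criterion}
There are constants $\delta_0$ and $\epsilon>0$, depending only on $g,n,p$, such that the following holds. If $S_{\Gamma'}$ is covered by rational or elliptic curves, then there is a boundary element $u$ with $\delta(u)\leq\delta_0$ for which
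\[
\{\gamma\in\Gamma_\infty\mid\gamma^{-1}u\gamma\in\Gamma'\}
\]
has measure greater than $\epsilon$ in $\Gamma_\infty$.
\end{thm}
\begin{proof}
\emph{Choice of the constants.} Put $g'=64g$, and let $C\geq1$ be an integer with $C\geq c\,g^2p^g$, where $c$ is given by Lemma \ref{lem:constant-model}. By (F2) there is an integer $a_0$ such that $a_0\lambda-D$ is generated over $\cA_{g'}$ by its global sections on $\bA_{g'}$. We put
\[
R=4C,\qquad M=4Ca_0,\qquad\delta_0=\Delta_{g'}(M).
\]
Consider a germ of curve which meets two boundary components with multiplicities $m_i,m_j>0$. Blowing up their intersection lowers the multiplicity of the germ along the reduced boundary by $\min(m_i,m_j)$. We blow up all pairwise intersections of boundary components one after the other, and we repeat this $M$ times. On the resulting $\widetilde\cA$, a germ with $0<\ord f^*D\leq M$ meets exactly one boundary component $D_i$, and it does so with multiplicity at most $M$. Let $\eta$ be given by Proposition \ref{prop:sections} for $\widetilde\cA$ and $R$, and put $\epsilon=\eta/M$.

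Suppose now that $B\dashrightarrow(S_{\Gamma'})_k$ is as in the definition, and that no boundary element has the stated property. We will reach a contradiction. Let $\Omega=\overline K$, and extend the inclusion $\FF(S_{\Gamma'})\subset K$ to an embedding $\overline F\subset\Omega$.

\emph{A model of small height.} Since $b\leq1$, Theorem \ref{thm:arakelov} gives $A'$, $p$-isogenous to $A_K$, with $h(A')\leq g^2p^gs(A_K)$. Apply Lemma \ref{lem:constant-model} to $A'$. We obtain a curve $B_1$ with function field $K_1\subset\Omega$, and a principally polarized $p$-constant $Z$ over $K_1$ with a $p$-isogeny $P_{K_1}\to Z$. All the points of $B_1$ above the bad points of $A_K$ are bad for $Z$. Hence
\begin{equation}\label{eq:upper}
h(Z)\leq C\,s(Z).
\end{equation}
We also have $h(Z)>0$. Otherwise $Z$ would be defined over $k$, and so would $P_\Omega$, by Lemma \ref{lem:igusa}(1). By the rigidity of abelian subvarieties and of homomorphisms, $A_\Omega$ with its polarization and level structure would then be defined over $k$. As the moduli map is generically finite, this would give $F\subset k$, and the map from $B$ would be constant.

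Let $f\colon B_1\to\bA_{g'}$ be the moduli map of $Z$. We call a bad point $v$ \emph{shallow} if $\ord_vf^*D\leq M$, and \emph{deep} otherwise. From $a_0h(Z)\geq\deg f^*D$ we get
\begin{equation}\label{eq:deep}
\#\{\text{deep points}\}\leq\frac{a_0}{M}\,h(Z)=\frac{h(Z)}{4C}.
\end{equation}

\emph{The variety on which we count.} Choose $N$ prime to $p$ such that $\Gamma'$ contains the kernel of the action of $\Gamma$ on $P[N]$. Fix a basis of $P[N](\overline F)$, and write $\gamma\mapsto\bar\gamma$ for the resulting map from $\Gamma$ to $Q=\GL_{2g'}(\ZZ/N)$. Let $\cM$ be the normalization of $\widetilde\cA$ in the $Q$-torsor of bases of the $N$-torsion over $\cA_{g'}$. Through the $p$-isogeny our basis becomes a basis of $Z[N]$, and so defines a point $x\in\cM(\Omega)$. Let $Y\subset\cM$ be the closure of its image, with the reduced structure. It has dimension $d\geq1$ because $h(Z)>0$.

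We claim that $Y$ is stable under $\overline\Gamma_\infty$. By Lemma \ref{lem:igusa}(2), $Z_\Omega$ is the base change of a quotient $Z_\infty$ of $P_{F_\infty}$. The $n$-torsion of $Z_\infty$ is constant. So the Galois group acts on the lattice of geometric homomorphisms $Z_\infty\to Z_\infty^\vee$ through a finite group which is trivial modulo $n$, hence trivially. Thus the polarization and the level $n$ structure are defined over $F_\infty$, and $x$ is an $\overline F$-point above an $F_\infty$-point of $\cA_{g'}$. Its Galois conjugates are its translates by $\overline\Gamma_\infty$, and they all have the same image in the scheme $\cM$. This proves the claim.

\emph{Marked components.} The cover $\pi\colon\cM\to\widetilde\cA$ is tame by (F4). By Abhyankar's lemma it is locally a disjoint union of quotients of Kummer covers. Consequently, for each $i$, the irreducible components of $\pi^{-1}(D_i)$ are pairwise disjoint. Fix a generator of $\prod_{\ell\neq p}\ZZ_\ell(1)$. For each such component $\Theta$ it determines a generator $u(\Theta)\in Q$ of the inertia group, and $u(\Theta q)=q^{-1}u(\Theta)q$. We say that $\Theta$ is \emph{marked with exponent $m$}, for $1\leq m\leq M$, if $u(\Theta)^m=\bar u$ for some boundary element $u\in\Gamma'$ with $\delta(u)\leq\delta_0$.

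Fix $\Theta$ and $m$, and suppose that some translate of $\Theta$ by $\overline\Gamma_\infty$ is marked with exponent $m$. Then $u(\Theta)^m=\bar u$ for a boundary element $u\in\Gamma$ with $\delta(u)\leq\delta_0$. The translate $\Theta\bar\gamma$ can be marked with exponent $m$ only if $\gamma^{-1}u\gamma\in\Gamma'$, and by hypothesis these $\gamma$ form a set of measure at most $\epsilon$. So in each $\overline\Gamma_\infty$-orbit the proportion of marked components is at most $M\epsilon=\eta$.

Let $E_i$ be the restriction to $Y$ of the part of $\pi^*D_i$ supported on the marked components. Since $Y$ and $H$ are invariant, the components in one orbit contribute equally to $H^{d-1}\cdot\pi^*D_i|_Y$. Hence $H^{d-1}\cdot E_i\leq\eta\,H^{d-1}\cdot\pi^*D_i|_Y$. By Proposition \ref{prop:sections} there is a nonzero section $\theta$ of $t\lambda$ on $Y$ vanishing on every $RtE_i$.

\emph{Conclusion.} Let $B_N\to B_1$ be the Galois cover defined by $Z[N]$. The point $x$ gives a morphism $B_N\to Y$ sending the generic point to the generic point, so $\theta$ does not vanish identically on $B_N$.

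Let $w\in B_N$ lie above a shallow point $v$, at which $B_1$ meets $D_i$ with multiplicity $m\leq M$. Let $\Theta$ be the component of $\pi^{-1}(D_i)$ containing the image of $w$. Our fixed generator of the tame inertia at $w$ acts by $u(\Theta)^m$. This is the image of a boundary element $u$, and $u\in\Gamma'$ because $K_1$ contains $\FF(S_{\Gamma'})$. Since $T$ is a direct summand of the Tate module of $Z$, (F5) gives $\delta(u)\leq\delta_0$. So $\Theta$ is marked, and $\ord_w\theta$ is at least $Rt$ times the ramification index of $w$ over $v$. Summing over $w$ and dividing by $t\deg(B_N/B_1)$ we obtain
\[
\#\{\text{shallow points}\}\leq\frac{h(Z)}{R}=\frac{h(Z)}{4C}.
\]
Together with \eqref{eq:deep} and \eqref{eq:upper} this gives $h(Z)\leq h(Z)/2$, which contradicts $h(Z)>0$.
\end{proof}

\section{Applications and examples}

\subsection{Shimura varieties of Hodge type}
\begin{ass}
Let $(G,X)$ be a Shimura datum of Hodge type, with a fixed symplectic representation of dimension $2g$ and a lattice in it. Let $p>2$, and let $\sK_p\subset G(\QQ_p)$ be hyperspecial. Let $\sK^p\subset G(\mathbb A_f^p)$ be a neat compact open subgroup which preserves the lattice and acts trivially on it modulo $n$. We denote by $S$ a connected component of the fiber over $\FF$ of the canonical integral model \cite{Ki} of level $\sK_p\sK^p$.
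\end{ass}

The variety $S$ is smooth, and it carries a polarized abelian scheme $A$ with finite moduli map. The \emph{tower over $S$} is the set of isomorphism classes of the covers of $S$ which occur as connected components of the special fibers of level $\sK_p\sK'$, with $\sK'\subset\sK^p$ open. Each of these is one of the covers $S_{\Gamma'}$.

\begin{thm}\label{thm:main}
Assume that $G^{\mathrm{ad}}$ is $\QQ$-simple. Then only finitely many members of the tower over $S$ are covered by rational or elliptic curves. In particular only finitely many are uniruled, and only finitely many are unirational.
\end{thm}

We need two known facts about $S$.
\begin{enumerate}
\item[(S1)] The $\mu$-ordinary locus is open and dense in $S$, and the $p$-divisible groups of its geometric points are all isomorphic (\cite{Mo} in the PEL case, \cite{Wo} and \cite{SZ} in general). So the fibers of $A$ over this locus are $p$-constant, and Theorem \ref{thm:criterion} applies.

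\item[(S2)] The integral model has a smooth toroidal compactification whose boundary is a relative normal crossings divisor \cite{MP}. By specialization of tame fundamental groups \cite[Exp.~XIII]{SGA1}, the global and local monodromy of $S$ can therefore be computed on the complex fiber. Thus, up to conjugation in $G(\mathbb A_f^p)$, the group $\Gamma$ is the closure of an arithmetic subgroup $\Gamma_\QQ\subset G^{\mathrm{der}}(\QQ)$. Each boundary element is conjugate to a topological generator of the closed subgroup generated by a nontrivial unipotent element of $\Gamma_\QQ$.
\end{enumerate}

Let $G^{\mathrm{sc}}$ be the simply connected cover of $G^{\mathrm{der}}$, and let $\mathfrak g$ be its Lie algebra. By (S2) and strong approximation, for every sufficiently small compact open subgroup $\mathbf K=\prod_\ell\mathbf K_\ell$ of $G^{\mathrm{sc}}(\mathbb A_f)$, forgetting the component at $p$ gives a homomorphism $\rho\colon\mathbf K\to\Gamma$ with open image.

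\begin{lem}\label{lem:open}
If $\mathbf K$ is small enough, then $\rho(\mathbf K)\subset\Gamma_\infty$.
\end{lem}
\begin{proof}
The $p$-adic Lie group $\Gamma/\Gamma_\infty$ has a torsion-free open pro-$p$ subgroup, and we may assume that $\mathbf K$ maps into it. For $\ell\neq p$ the group $\mathbf K_\ell$ has an open pro-$\ell$ subgroup. Its image is therefore finite, hence trivial. The lemma follows, since $\mathbf K_p$ is killed by $\rho$ and the $\mathbf K_\ell$ generate a dense subgroup of $\mathbf K$.
\end{proof}

We fix such a $\mathbf K$, and a lattice $\Lambda\subset\mathfrak g$ whose completions $\Lambda_\ell$ are stable under it. For $x\in\mathbf K$ let $m_\ell(x)$ be the supremum of the integers $m\geq0$ such that
\[
(\Ad x_\ell-1)(\Lambda_\ell\cap\mathfrak h)\subset\ell^m\Lambda_\ell
\]
for some simple ideal $\mathfrak h$ of $\mathfrak g\otimes\QQ_\ell$. Put $m(x)=\prod_{\ell\neq p}\ell^{m_\ell(x)}$. We use the following qualitative form of the volume estimate of Finis and Lapid \cite[\S5]{FL}. Estimates of this kind also underlie the Benjamini-Schramm convergence of congruence covers \cite{ABB}.

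\begin{thm}[Finis, Lapid]\label{thm:FL}
Let $\epsilon>0$ and $L>0$. Only finitely many open subgroups $\mathbf K'$ with $\mathbf K_p\subset\mathbf K'\subset\mathbf K$ contain an element $x$ such that $m(x)\leq L$ and the set $\{y\in\mathbf K\mid y^{-1}xy\in\mathbf K'\}$ has measure at least $\epsilon$.
\end{thm}

The next lemma compares the invariants $m$ and $\delta$. It is here that simplicity is needed.

\begin{lem}\label{lem:depth}
Assume that $G^{\mathrm{ad}}$ is $\QQ$-simple. There is a constant $c'$ such that $m(x)\leq c'\,\delta(\rho(x))$ whenever $\rho(x)$ is a positive power of a boundary element.
\end{lem}
\begin{proof}
Fix $\ell\neq p$, and write $1+\nu$ for the action of $\rho(x)$ on $T_\ell A$. Then $\nu\in\mathfrak g\otimes\QQ_\ell$ and $\nu^2=0$. Let $\mathfrak h$ be a simple ideal with complement $\mathfrak h'$, and write $\nu=\nu_1+\nu_2$ accordingly. By (S2), $\nu$ is conjugate to a nonzero multiple of a nonzero element of $\mathfrak g$. The intersection $\mathfrak g\cap\mathfrak h'$ is a proper ideal of the simple algebra $\mathfrak g$, so it is zero. Hence $\nu_1\neq0$.

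Decompose $T_\ell A\otimes\overline\QQ_\ell$ into irreducible representations $V_1\otimes V_2$ of $\mathfrak h\times\mathfrak h'$. If the nilpotent elements $\nu_1$ and $\nu_2$ both acted nontrivially on a summand, then $\nu^2$ would be nonzero on it. So the rank $r$ of $\nu$ is the sum of the ranks of $\nu_1$ and $\nu_2$, and $\nu_2$ has rank less than $r$. It follows that if $\nu_1\in\ell^j\End(T_\ell A)$ with $j>0$, then all the $r\times r$ minors of $\nu$ are divisible by $\ell^j$. In that case $\ell^j$ divides $\delta(\rho(x))$.

On $\mathfrak h$ we have $\ad\nu_1=(\Ad x_\ell-1)-\frac12(\Ad x_\ell-1)^2$. The map $\ad$ is injective on $\mathfrak h$. For almost all $\ell$ the lattice $\Lambda_\ell$ is the direct sum of the $\Lambda_\ell\cap\mathfrak h$, it is contained in $\End(T_\ell A)$, and $\ad$ remains injective modulo $\ell$. So there are integers $c_\ell\geq0$, independent of $x$ and almost all zero, such that the inclusion $(\Ad x_\ell-1)(\Lambda_\ell\cap\mathfrak h)\subset\ell^m\Lambda_\ell$ implies $\nu_1\in\ell^{m-c_\ell}\End(T_\ell A)$. We take $c'=\prod\ell^{c_\ell}$.
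\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\Gamma_1=\rho(\mathbf K)$ and $e=[\Gamma:\Gamma_1]!$. Assume that $S_{\Gamma'}$ is covered by rational or elliptic curves, and let $u$ be given by Theorem \ref{thm:criterion}. The set of $\gamma\in\Gamma_\infty$ with $\gamma^{-1}u\gamma\in\Gamma'$ has relative measure greater than $\epsilon$ in some coset $\gamma_0\Gamma_1$, and we can choose $\gamma_0$ in this set. Replacing $u$ by $\gamma_0^{-1}u\gamma_0$, we may assume that $u\in\Gamma'$ and that $\{\gamma\in\Gamma_1\mid\gamma^{-1}u\gamma\in\Gamma'\}$ has measure greater than $\epsilon$ in $\Gamma_1$.

We have $u^e\in\Gamma_1$. Choose $x\in\mathbf K$ with $\rho(x)=u^e$, and put $\mathbf K'=\rho^{-1}(\Gamma')$. Then $\mathbf K'$ contains $x$ and $\mathbf K_p$, and the set of $y\in\mathbf K$ with $y^{-1}xy\in\mathbf K'$ has measure greater than $\epsilon$. Since $u^e-1=e(u-1)$, Lemma \ref{lem:depth} gives $m(x)\leq c'e^{2g}\delta_0$.

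By Theorem \ref{thm:FL} there are finitely many possibilities for $\mathbf K'$. Each $\rho(\mathbf K')$ is open in $\Gamma$, so it is contained in only finitely many subgroups $\Gamma'$.
\end{proof}

\begin{rem}
We do not treat the coarse moduli spaces at levels which are not neat, nor covering families of curves of genus at least two. Our constants depend on $p$, and we do not know whether the finite set of exceptions can be bounded independently of $p$.
\end{rem}

\subsection{Principal level}
At a large principal level there are no shallow points. The count of Section 2 is then unnecessary, and we can control all curves, whether they move or not.

\begin{prop}\label{prop:principal}
There is $N_0=N_0(g,n,p)$ with the following property. Let $B$ have genus at most one, and let $A$ be an abelian variety of dimension $g$ over $K$ with $A[N]$ constant for some $N\geq N_0$ prime to $p$. Then $A$ is $p$-isogenous to an abelian variety defined over $k$.
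\end{prop}
\begin{proof}
Let $a\lambda-D$ be generated over $\cA_{8g}$ by its global sections. Put $M=8ag^2p^g$ and $N_0=\Delta_{8g}(M)+1$. Take $A'$ as in Theorem \ref{thm:arakelov}, and let $f$ be the moduli map of $Z=(A'\times A'^\vee)^4$. Then
\[
\deg f^*D\leq a\,h(Z)\leq M\,s(A).
\]
By (F4) and (F5), $\ord_vf^*D>M$ at every bad point. Hence $s(A)=0$ and $h(Z)=0$. So $Z$ is defined over $k$, and so is its abelian subvariety $A'$.
\end{proof}

\begin{cor}
Let $(G,X)$ be any datum of Hodge type, and assume that $\sK^p$ acts trivially on the lattice modulo some $N\geq N_0$ prime to $p$. Then no curve of geometric genus at most one in $S_k$ meets the $\mu$-ordinary locus.
\end{cor}
\begin{proof}
Over the function field of such a curve, $A$ is $p$-constant by (S1), and it is $p$-isogenous to a constant variety by Proposition \ref{prop:principal}. By Lemma \ref{lem:igusa}(1) it is geometrically defined over $k$. This is impossible, since the moduli map is finite.
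\end{proof}

\subsection{Other examples}

\begin{ex}{\textbf{(Unitary groups at inert primes)}}
Let $G$ be the group of unitary similitudes of a hermitian form of signature $(r,r')$, with $r>r'\geq1$, over an imaginary quadratic field in which $p$ is inert. The Shimura variety is not compact, and its reduction has no ordinary point \cite{We}. The adjoint group is $\QQ$-simple, so Theorem \ref{thm:main} applies.
\end{ex}

\begin{ex}{\textbf{(Central leaves)}}
Let $S\subset\cA_g$ be a central leaf which is not supersingular; here $p=2$ is allowed. It is smooth \cite{Oo}, and its generic fiber is $p$-constant by definition. Chai and Oort \cite{CO} proved that such a leaf is irreducible at every level prime to $p$. So $\Gamma$ is the principal congruence subgroup of level $n$ of $\prod_{\ell\neq p}\mathrm{Sp}_{2g}(\ZZ_\ell)$. The boundary elements of $S$ are among those of $\cA_g$, so the proof of Theorem \ref{thm:main} applies without change. Only finitely many of the covers $S_{\Gamma'}$ are covered by rational or elliptic curves.
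\end{ex}

\begin{ex}{\textbf{(The supersingular locus)}}
The components of the supersingular locus of $\cA_2$ are the rational curves of Moret-Bailly \cite{MB81}. They have no point of bad reduction, and they lift to every level prime to $p$. So Theorem \ref{thm:criterion} fails without the hypothesis of $p$-constancy, and the isogeny cannot be omitted in Theorem \ref{thm:arakelov} or in Proposition \ref{prop:principal}.
\end{ex}

\begin{ex}{\textbf{(Products)}}
Let $p\geq5$ and $G=\GL_2\times_{\mathbb G_m}\GL_2$. The tower over the product of modular curves $Y(3)\times Y(3)$ contains the surfaces $Y(3)\times Y(3N)$ for all $N$ prime to $p$. They are all uniruled, because $Y(3)$ is rational. So the simplicity of $G^{\mathrm{ad}}$ cannot be dropped from Theorem \ref{thm:main}.
\end{ex}

\end{document}
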